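\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label=(\roman*),topsep=2pt,itemsep=0pt}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\sub}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\es}{\emptyset}
\newcommand{\eps}{\varepsilon}
\newcommand{\oO}{\omega}
\newcommand{\tT}{\theta}
\newcommand{\LL}{\Lambda}
\newcommand{\GG}{\Gamma}
\newcommand{\step}[1]{\medskip\noindent{\em #1}}

\title{The existence of designs in sparse typical hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how much typicality is needed in Keevash's theorem on clique decompositions when no lower bound on the density is assumed. A large $K^r_q$-divisible $r$-graph of density $d$ has a $K^r_q$-decomposition if all intersections of $O_r(q^{r-1})$ neighbourhoods have the expected size up to a small constant relative error. If the relative error is at most a small multiple of $d^{O_r(q^{r-1})}$, then it is enough to intersect $h_r=\max_j 2^{j-1}\binom{r}{j}$ neighbourhoods, whatever the value of $q$. The order $q^{r-1}$ is best possible in both statements, and the value $h_r$ is exactly best possible for large $q$. We also extend Keevash's theorem on extendable regular multigraphs to densities $n^{-\alpha}$ with $\alpha$ of the optimal order $q^{1-r}$.
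\end{abstract}

\section{Introduction}

A \emph{$K^r_q$-decomposition} of an $r$-uniform hypergraph (or \emph{$r$-graph}) $G$ is a partition of its edges into copies of $K^r_q$, the complete $r$-graph on $q$ vertices. When $G$ is complete this is a Steiner system. A decomposition can only exist if $G$ is \emph{$K^r_q$-divisible}, meaning that for $0\le i\le r$ the number of edges containing any given $i$-set is a multiple of $\binom{q-i}{r-i}$.

Keevash \cite{K} settled the Existence Conjecture for designs by proving that divisibility is sufficient for every large $r$-graph that is pseudorandom enough and not too sparse. In this paper we ask how much pseudorandomness and how much density are really required.

\subsection{Results}

We use the notion of pseudorandomness from \cite{K}. For a family $A$ of $(r-1)$-sets, let $N_G(A)$ be the set of vertices $v$ such that $f\cup\{v\}$ is an edge of $G$ for all $f\in A$.

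\begin{defn}
Let $G$ be an $r$-graph on $n$ vertices with density $d=|G|/\binom nr$. We call $G$ \emph{$(c,h)$-typical} if $|N_G(A)|=(1\pm|A|c)d^{|A|}n$ whenever $|A|\le h$.
\end{defn}

By \cite[Theorem 1.4]{K}, a large $K^r_q$-divisible $(c,h)$-typical $r$-graph has a $K^r_q$-decomposition if $d>n^{-\alpha}$ and $c<c_0d^{h^2}$. The proof there takes $h=2^{50q^3}$, and $\alpha$ doubly exponentially small in $q$. Our first theorem has no density hypothesis. It also shows that one can make $c$ independent of $d$, or make $h$ independent of $q$. Put
\[ h_r=\max_{1\le j\le r}2^{j-1}\tbinom rj,\qquad\text{so that}\quad h_2=2,\quad h_3=6,\quad h_4=16,\quad h_5=40. \]

\begin{theo}\label{main}
For each $r\ge2$ there is $C=C(r)$ such that for each $q>r$ there are $c_0>0$ and $n_0$ with the following property. Let $G$ be a $K^r_q$-divisible $(c,h)$-typical $r$-graph of density $d$ on $n>n_0$ vertices. Suppose that
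\begin{enumerate}
\item $h\ge Cq^{r-1}$ and $c\le c_0$, or
\item $h\ge h_r$ and $c\le c_0d^{Cq^{r-1}}$.
\end{enumerate}
Then $G$ has a $K^r_q$-decomposition.
\end{theo}

For example, in a graph it is enough to control degrees and codegrees, however large the clique is. Random $r$-graphs satisfy either typicality assumption down to density $n^{-\alpha}$ with $\alpha=\Omega_r(q^{1-r})$. This is the right order, as they contain no $K^r_q$ at all when $\alpha>q/\binom qr$. The next theorem shows that the other parameters are also sharp.

\begin{theo}\label{sharp}
For each $r\ge 2$ there is $q_0(r)$, with $q_0(2)=3$ and $q_0(3)=6$, such that the following holds. Let $q>r$, $h\ge1$, $\beta\ge0$ and $c_0>0$. Suppose that
\begin{enumerate}
\item $h+\beta<\frac1{3q}\binom qr$, or
\item $h<h_r$ and $q\ge q_0(r)$.
\end{enumerate}
Then for all large $n$ there is a $K^r_q$-divisible $r$-graph on $n$ vertices, of some density $d$, that is $(c_0d^\beta,h)$-typical and has no $K^r_q$-decomposition. In case (ii) we can take $d=1/2+o(1)$.
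\end{theo}

Thus, for $q\ge q_0(r)$, the assumption of $(c_0d^\beta,h)$-typicality is sufficient precisely when $h\ge h_r$ and $h+\beta$ is at least of order $q^{r-1}$. The first condition is exact, and the second is determined up to a factor depending only on $r$.

The general form of Keevash's theorem replaces typicality by extendability and a robust fractional decomposition, and allows multiple edges. We prove a version in which both assumptions are measured relative to a density $d$.

\begin{theo}\label{main+}
For each $r\ge1$ there is $C=C(r)$ such that for each $q>r$ there is $b$ with the following property. Let $0<\oO\le1/2$, $0<d\le1$ and $n\ge d^{-Cq^{r-1}}\oO^{-b}$. Let $G$ be a $K^r_q$-divisible $r$-multigraph on $n$ vertices, with edge multiplicities $G_e$, such that
\begin{enumerate}
\item $\oO d^{|A|}n\le|N_G(A)|\le\oO^{-1}d^{|A|}n$ whenever $|A|\le\binom{2q-1}{r-1}$, and
\item the $q$-sets $Q$ spanning cliques of $G$ have weights $w_Q$ with $\oO\le w_Q\,d^{\binom qr-1}n^{q-r}\le\oO^{-1}$ and $\sum_{Q\supseteq e}w_Q=(1\pm\oO^b)G_e$ for every edge $e$.
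\end{enumerate}
Then $G$ has a $K^r_q$-decomposition.
\end{theo}

The case $d=1$ gives \cite[Theorem 1.10]{K}, except for the numerical values of its exponents, which we do not track. The gain is that the accuracy required in (ii) does not depend on $d$.

\subsection{Previous work}

The existence of designs was proved for $r=2$ by Wilson \cite{W1}, and in general by Keevash \cite{K}, who extended his method in \cite{K2}. Glock, K\"uhn, Lo and Osthus \cite{GKLO} gave a proof by iterative absorption. Their theorem on typical hypergraphs assumes that $d$ is fixed, that $h$ is large in terms of $q$, and that $c$ is at most a multiple of $d^h$. Further proofs are due to Delcourt and Postle \cite{DP} and to Keevash \cite{K3}. In all earlier results for typical hypergraphs that we know of, $h$ grows with $q$ and $c$ tends to zero with $d$.

More is known when the host is truly random. Delcourt, Kelly and Postle \cite{DKP} found near-optimal $K_q$-packings in $G(n,p)$ for $p\ge n^{-2/(2q+1)+o(1)}$, and for $p\ge n^{-1/3+o(1)}$ when $q=3$. They raised the question of whether typicality is enough in this range. Theorem \ref{main} shows that it is, up to a constant factor in the exponent. For fractional decompositions of random hypergraphs, Joos and Smith \cite{JS} found the threshold exponent and Tran \cite{T} found the order of the threshold.

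\subsection{Proof strategy}

We follow the plan of iterative absorption \cite{BKLO,GKLO}. We set aside an absorber and then push the uncovered edges into smaller and smaller sets of vertices, using induction on $r$ to decompose links. This covering procedure and the boosting of regularity are from \cite{GKLO}. Two new difficulties arise at our densities.

The first is that we cannot afford to lose any power of the density in an error term. We therefore compare every object with the original host through averages over common neighbourhoods, normalised to be of constant order. We also strengthen the induction hypothesis so that it supplies a random decomposition which covers no set with much more than its natural probability. As in the work of Sah, Sawhney and Simkin \cite{SSS}, the nested sets of vertices are chosen at random for this purpose.

The second is that absorbers cannot be assembled from pieces of bounded size. To see this, suppose that a $3$-graph has two $K^3_q$-decompositions with no common clique. The de Bruijn--Erd\H{o}s theorem, applied in a link, shows that each non-isolated vertex is in at least $q-1$ cliques of each. So there are $\Omega(q^3)$ edges per vertex, and for large $q$ no bounded configuration of this kind appears in a random $3$-graph of density $n^{-\Theta(1/q^2)}$. We use instead sparse pieces whose size is polynomial in $1/d$. Each piece moves the edges at one vertex to another vertex, like the transformers of \cite{BKLO,GKLO}. We build it from two decompositions in a common link, one from the nibble and one from the induction. We combine the pieces using integral decompositions, anti-edges and fake edges, as in \cite{DP,DKP2,K3,P}.

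For Theorem \ref{main}(ii) we show that $h_r$-typicality makes most small sets of vertices behave as in a random $r$-graph, and we run the whole argument within the family of such sets.

\subsection{Organisation}

Section \ref{sec:pre} collects our tools and states the result that we prove by induction, Theorem \ref{tech}. Section \ref{sec:approx} contains the nibble and the covering step, and Section \ref{sec:abs} constructs the absorber. In Section \ref{sec:proofs} we prove Theorem \ref{tech} and deduce Theorems \ref{main} and \ref{main+}. Section \ref{sec:sharp} proves Theorem \ref{sharp}, and Section \ref{sec:end} lists some open questions.

\subsection{Notation and terminology}

We identify a hypergraph with its edge set, and with the corresponding integer vector. We write $k=\binom qr$ and $f+v=f\cup\{v\}$. Divisibility is defined for any integer vector $J$ indexed by $r$-sets by counting edges with their coefficients. It is preserved by integer combinations. The \emph{link} $J(S)$ is given by $J(S)_f=J_{S\cup f}$. If $J$ is $K^r_q$-divisible and $|S|=i$ then $J(S)$ is $K^{r-i}_{q-i}$-divisible. The average of a function $\phi$ over a set $U$ is $\E_U\phi$.

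The integer $R\ge1$ is the uniformity of the original host, and $0\le r\le R$ is the variable in the induction. Implicit constants depend only on $q$ and $R$, except in Section \ref{sec:sharp}. We always have $0<\oO\le1/2$, so constant factors can be absorbed into $\oO^{\pm O(1)}$. An event holds w.h.p.\ if its probability tends to $1$.

\section{Preliminaries}\label{sec:pre}

\subsection{Concentration of probability}

Besides Chernoff bounds, we use Hoeffding's inequality \cite{H} in the following form. If $X$ is the average of $N$ independent variables in $[0,B]$, or of $N$ samples without replacement from a list of numbers in $[0,B]$, then $\mb P(|X-\E X|>t)\le2\exp(-2Nt^2/B^2)$. For random processes we use the following standard estimate.

\begin{lemma}\label{dom}
Let $X_i\in[0,B]$ be adapted to a filtration $(\mc F_i)$, and suppose that $\sum_i\E[X_i\mid\mc F_{i-1}]\le\mu$ always. Then $\mb P(\sum_iX_i\ge2\mu+t)\le e^{-t/B}$.
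\end{lemma}

\begin{proof}
As $e^x\le1+2x$ on $[0,1]$, the sequence $\exp\big(B^{-1}\sum_{i\le j}(X_i-2\E[X_i\mid\mc F_{i-1}])\big)$ is a supermartingale. Apply Markov's inequality.
\end{proof}

\subsection{Approximate and integral decompositions}

We quote a form of the nibble due to Ehard, Glock and Joos, and the theorem of Graver and Jurkat and of Wilson on integral designs.

\begin{theo}[{\cite[Theorem 1.2]{EGJ}}]\label{egj}
Let $k\ge2$, $\delta\in(0,1)$ and $\eps=\delta/50k^2$, and let $\Delta$ be large. Let $\mc H$ be a $k$-graph with degrees at most $\Delta$, codegrees at most $\Delta^{1-\delta}$ and at most $\exp(\Delta^{\eps^2})$ edges. Suppose we are given at most $\exp(\Delta^{\eps^2})$ functions $g:\mc H\to[0,\infty)$, each with total weight $g(\mc H)\ge\Delta^{1+\delta}\max g$. Then some matching $\mc M$ satisfies $g(\mc M)=(1\pm\Delta^{-\eps})g(\mc H)/\Delta$ for all of them.
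\end{theo}

\begin{theo}[\cite{GJ,W2}]\label{gjw}
On a set of at least $q+r$ vertices, every $K^r_q$-divisible integer vector is an integer combination of copies of $K^r_q$.
\end{theo}

\subsection{Systems}

A decomposition of a link must respect constraints of several uniformities. The next definition records these, together with a family of well-behaved sets.

\begin{defn}
A \emph{system of order $r$} on an $n$-set $V$ consists of
\begin{enumerate}
\item a family of \emph{good} subsets of $V$, closed under taking subsets and containing all sets of size at most $r$;
\item numbers $d_j\in(0,1]$ and a function $\nu$ on subsets of $V$, such that $\nu(T)\in\{0,1/d_{|T|}\}$ if $r\le|T|\le R$, and $\nu(T)=1$ otherwise.
\end{enumerate}
Its \emph{edges} are the $r$-sets $e$ with $\nu(e)>0$, and they form an $r$-graph $G$. Put $\nu[T]=\prod_{T'\sub T}\nu(T')$ if $T$ is good, and $\nu[T]=0$ otherwise. We call $T$ a \emph{clique} if $\nu[T]>0$.
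\end{defn}

Each system comes with a block size $q>r$, and a \emph{block} is a clique of size $q$. Packings and decompositions in a system always consist of blocks. The \emph{leave} of a packing consists of the edges that it does not cover. A set of more than $2q$ vertices is regarded as good if all of its $2q$-subsets are good.

\begin{defn}
A \emph{test} is a pair $\tau=(T,A)$, where $T$ is good, $|T|<2q$ and $A\sub2^T$. Put $\nu_\tau(v)=\prod_{f\in A}\nu(f+v)$ if $v\notin T$ and $T+v$ is good, and $\nu_\tau(v)=0$ otherwise. The system is \emph{$(\oO,\tT,m)$-extendable} if
\begin{enumerate}[label=(E\arabic*)]
\item $\oO\le\E_V\nu_\tau\le\oO^{-1}$ and $\max\nu_\tau\le\tT^{-1}$ for every test $\tau$;
\item $\E_V\nu_\tau\ge1-1/m$ for every test $\tau=(T,\es)$.
\end{enumerate}
\end{defn}

Condition (E2) says that good sets stay good on adding almost any vertex. It implies $n\ge m$. By applying (E1) one vertex at a time, for $|T|\le t\le2q$ we obtain
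\begin{equation}\label{count}
\frac{(\oO n)^{t-|T|}}{(t-|T|)!}\,\nu[T]\ \le\sum_{Q\supseteq T,\ |Q|=t}\nu[Q]\ \le\ (n/\oO)^{t-|T|}\,\nu[T].
\end{equation}

\begin{defn}
Given $u:\binom Vq\to[\oO,\oO^{-1}]$, define $\LL$ on good sets of size at most $q$ by $\LL(Q)=u(Q)$ for $|Q|=q$, and
\begin{equation}\label{rec}
\LL(T)=\E_{v\in V}\ \nu_{(T,2^T)}(v)\,\LL(T+v)\qquad\text{for }|T|<q.
\end{equation}
The system is \emph{$(\oO,c)$-regular} if there is such a $u$ with $\LL(e)=1\pm c$ for all $e\in G$.
\end{defn}

Under (E1) we have $\oO^{q+1}\le\LL\le\oO^{-q-1}$. The connection with fractional decompositions is that the weights
\begin{equation}\label{weights}
w_Q=(q-r)!\,d_r\,u(Q)\,\nu[Q]\,n^{r-q}\qquad\text{satisfy}\qquad\sum_{Q\supseteq e}w_Q=\LL(e)\ \text{ for }e\in G.
\end{equation}
We call a random packing \emph{$B$-diffuse} if every set $T$ with $r\le|T|\le R$ lies in one of its blocks with probability at most $B\,d_r\,\nu[T]\,n^{r-|T|}$. Our main technical result is the following.

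\begin{theo}\label{tech}
For $0\le r\le R$ there is $\kappa=\kappa(r,R)\in\mb N$ such that for every $q>r$ there is $b$ with the following property. Let $0<\oO\le1/2$ and $0<\tT\le1$. Suppose that a system of order $r$ is $(\oO,\tT,\tT^{-\kappa}\oO^{-b})$-extendable and $(\oO,\oO^b)$-regular, and that $G$ is $K^r_q$-divisible. Then $G$ has an $\oO^{-b}$-diffuse random decomposition.
\end{theo}

It is essential that $\kappa$ does not depend on $q$. The statement remains true if $\kappa$ or $b$ is increased.

\subsection{Perturbations}

Fix an $(\oO,\tT,m)$-extendable system and a function $u$ as above. Let $U\sub V'\sub V$, and let $\nu'$ be any non-negative function on subsets of $V'$. We define $\nu'[T]$ and $\nu'_\tau$ as for $\nu$, with the same good sets. A test $(T,A)$ is \emph{in $V'$} if $T\sub V'$.

We say that $(\nu',U)$ is \emph{$\eps$-close on $V'$} if
\[ |\E_U\,g\nu'_\tau-\E_V\,g\nu_\tau|\le\eps \]
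for every test $\tau=(T,A)$ in $V'$, both for $g=1$ and, when $|T|<q$, for $g(v)=\LL(T+v)$.

\begin{lemma}\label{close}
Suppose that $(\nu',U)$ is $\eps$-close on $V'$, where $\eps\le\oO/2$. Then $\oO/2\le\E_U\nu'_\tau\le2/\oO$ for all tests in $V'$. If $\LL'$ is defined by \eqref{rec} with $(\nu',U)$ in place of $(\nu,V)$, then $\LL'(T)=\LL(T)\pm\eps\oO^{-O(1)}$ for all good $T\sub V'$ with $|T|\le q$.
\end{lemma}

\begin{proof}
The first assertion is immediate. For the second, $\LL'=\LL$ on $q$-sets, and for $|T|<q$ we have $|\LL'(T)-\LL(T)|\le\eps+2\oO^{-1}\max_v|\LL'(T+v)-\LL(T+v)|$, with the maximum over $v\in U\sm T$ such that $T+v$ is good.
\end{proof}

A family $F$ of sets is \emph{$\gamma$-small for $(\nu',U)$ on $V'$} if
\[ \E_{v\in U}\ 1_{f+v\in F}\ \nu'_\tau(v)\le\gamma \]
for every test $\tau=(T,A)$ in $V'$ and every $f\in A$. If $\nu'$ and $\nu''$ agree outside $F$, then $\nu'_\tau(v)=\nu''_\tau(v)$ unless $f+v\in F$ for some $f\in A$. Hence, if $F$ is $\gamma$-small for both, passing from $\nu'$ to $\nu''$ increases the closeness parameter by at most $\gamma\oO^{-O(1)}$. We use this repeatedly.

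The next lemma will let us find a regular system inside any extendable one.

\begin{lemma}\label{rescale}
Let $0<\sigma\le1$ be such that $p(e):=\sigma\LL(e)\le1$ for all $r$-sets $e$. Let $\nu'$ be obtained by changing some values of $\nu$ to zero, on sets of size between $r$ and $R$. Let $\tilde\nu$ be obtained from $\nu'$ by dividing by $p(e)$ at each $r$-set $e$. If $(\tilde\nu,V)$ is $\eps$-close on $V$, where $\eps\le\oO/2$, then the system given by $\nu'$ is $((\sigma\oO)^{O(1)},\tT,m)$-extendable and $((\sigma\oO)^{O(1)},\eps\oO^{-O(1)})$-regular.
\end{lemma}

\begin{proof}
Extendability follows from Lemma \ref{close}, as $\sigma\oO^{q+1}\le p\le1$. Let $\tilde\LL$ be defined from $\tilde\nu$ and $u$. Let $\LL'$ be defined from $\nu'$ and $u'(Q)=\sigma u(Q)/\prod_{e\in\binom Qr}p(e)$. Then $\LL'(e)=\sigma\tilde\LL(e)/p(e)=\tilde\LL(e)/\LL(e)$, which is $1\pm\eps\oO^{-O(1)}$ by Lemma \ref{close}.
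\end{proof}

\subsection{Setting up the induction}\label{sub:par}

We now begin the proof of Theorem \ref{tech}. If $r=0$ then $G$ has no edges or $G=\{\es\}$. In the latter case we choose a single block $Q$ with probability $w_Q/\LL(\es)$, which is $\oO^{-O(1)}$-diffuse by \eqref{count}.

So let $r\ge1$. Choose $\kappa'$ and $b'$ for which the theorem holds for all smaller orders and all block sizes up to $q$. Here $\kappa'$ does not depend on $q$. Let $a$ be a large constant; no implicit constant will depend on $a$. Put
\[ \eta=\oO^a,\qquad\rho=\eta^4,\qquad M=\lceil\tT^{-20\kappa'}\eta^{-a}\rceil,\qquad\kappa=4000R^2\kappa',\qquad b=200R^2(a^2+1). \]
Then $m:=\tT^{-\kappa}\oO^{-b}\ge M^{200R^2}$. We call a quantity \emph{negligible} if it is at most $\eta^{\Omega(a)}$. Thus $M^{-\Omega(1)}$ is negligible, and a negligible quantity remains so when multiplied by $\eta^{-O(1)}$. For large $a$ the induction hypothesis gives the following.

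\begin{enumerate}[label=(IH)]
\item Suppose that a system of order less than $r$ and block size at most $q$ has divisible edge set, is $(\oO^{O(1)},\eta^{O(1)}\tT,M^{1/10}/2)$-extendable, and is $(\oO^{O(1)},\eta\oO^{-O(1)})$-regular. Then it has an $\oO^{-O(1)}$-diffuse random decomposition.
\end{enumerate}

Every function $g\nu'_\tau$ that we meet will be bounded by $\tT^{-1}\eta^{-O(1)}\le M^{1/10}$. We record three consequences, for sets $U\sub V'$ with $|U|\ge M$ and $|V'|\le|U|^2$. Each holds with probability at least $1-1/|U|$.

\begin{enumerate}[label=(C\arabic*)]
\item If $U\sub V'$ are uniformly random sets of given sizes, possibly conditioned on the positions of $O(1)$ given vertices, then $(\nu,U)$ is $|U|^{-1/10}$-close on $V'$.
\item Suppose that each $r$-set $e\sub V'$ is kept independently with probability $p(e)\ge\eta^{O(1)}$. Replace $\nu'(e)$ by $\nu'(e)/p(e)$ if $e$ is kept, and by $0$ otherwise. Then each average $\E_U\,g\nu'_\tau$ in the definition of closeness on $V'$ changes by at most $M^{-1/10}$.
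\item Suppose that a random process adds $r$-sets to an initially empty family $F$. Suppose that for each $(r-1)$-set $f$, each step adds at most $q$ sets $f+v$ with $v\in U$, and that for each $r$-set the conditional probabilities of adding it sum to at most $\gamma$. If $\E_U\nu'_\tau\le2/\oO$ for all tests in $V'$, then $F$ is $(4\gamma/\oO+M^{-1/10})$-small for $(\nu',U)$ on $V'$.
\end{enumerate}

For (C1), fix a test $(T,A)$, and condition on $T\sub V'$ and on $T\cap U$. By Hoeffding's inequality the test fails with probability at most $\exp(-|U|^{1/2})$. So the expected number of failing tests in $V'$ is $O(|V'|^{2q})\exp(-|U|^{1/2})$. For (C2), the terms for different $v$ depend on disjoint families of $r$-sets, so Hoeffding's inequality applies again. For (C3), apply Lemma \ref{dom} with $B=qM^{1/10}/|U|$ and $t=M^{-1/10}$.

\section{Approximate decomposition}\label{sec:approx}

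\subsection{Nibble}

Our first lemma does not involve the parameters of the induction. Its leave is polynomially small in $n$ even when the error in regularity is a constant.

\begin{lemma}\label{nibble}
For $q>r\ge1$ there is $b_0$ with the following property. Consider a system of order $r$ satisfying (E1) on $n\ge\tT^{-10}\oO^{-b_0}$ vertices. Let $H$ be a multigraph with support $G$ such that, for some $u$, we have $\LL(e)=(1\pm\oO^{b_0})H_e$ for all $e\in G$. Let $\mc F$ be a collection of at most $n^{3q}$ families of $r$-sets. Then $H$ has an $\oO^{-b_0}$-diffuse random packing whose leave always has at most $n^{-1/b_0}|F|+n^{1/2}$ distinct edges in each $F\in\mc F$.
\end{lemma}

\begin{proof}
Implicit constants in this proof do not depend on $b_0$. Note that $H_e\le\oO^{-O(1)}$.

\step{Step 1: an exact fractional decomposition.} Let $e$ be an edge in a clique $Y$ of size $q+r$. Theorem \ref{gjw}, applied to $q!$ copies of $e$, gives a function $\psi_{e,Y}=O(1)$ on the $q$-subsets of $Y$ with total weight $1$ on $e$ and $0$ on every other $r$-set. Let $\psi_e$ be its average over all such $Y$. With $w$ as in \eqref{weights}, put
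\[ w^*=w+\sum_{e\in G}(H_e-\LL(e))\psi_e, \]
so that $\sum_{Q\supseteq e}w^*_Q=H_e$ for all $e\in G$. Cliques of equal size have the same value of $\nu[\cdot]$. So by \eqref{count}, the proportion of cliques $Y\supseteq e$ that contain a given block $Q\supseteq e$ is at most $\oO^{-O(1)}n^{r-q}\nu[Q]/\nu[e]\le\oO^{-O(1)}w_Q$. For large $b_0$ it follows that $0\le w^*\le2w$. Using \eqref{count} again,
\begin{equation}\label{wT}
\sum_{Q\supseteq T}w^*_Q\le\oO^{-O(1)}d_r\,\nu[T]\,n^{r-|T|}.
\end{equation}
When $|T|=r+1$ this is at most $\oO^{-O(1)}/\tT n\le n^{-4/5}$.

\step{Step 2: sampling.} Let $\Delta=n^{1/10}$. Select each block $Q$ independently with probability $\Delta w^*_Q$, and for each edge of a selected block choose one of its copies in $H$ uniformly at random. This defines a $k$-graph $\mc H$ whose vertices are the copies of edges in $H$. Its expected degrees are $\Delta$, and its expected codegrees are less than $1$. By Chernoff bounds, with probability at least $1/2$ all degrees are $\Delta\pm\Delta^{2/3}$ and all codegrees are at most $\Delta^{1/2}$. We condition on this event.

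\step{Step 3: a random matching.} Call a matching in $\mc H$ \emph{acceptable} if its leave satisfies the required bounds. We claim that for each probability vector $g$ on the edges of $\mc H$ there is an acceptable matching $\mc M$ with $g(\mc M)\le2/\Delta$.

Delete the at most $\Delta^2$ edges with $g>\Delta^{-2}$. More than $\Delta^2$ edges remain, as $\mc H$ has at least $\oO\tT n\ge\Delta^8$ vertices. So on the remaining edges we can increase $g$ to a function $g'\le\Delta^{-2}$ of total weight $1$. For $F\in\mc F$, let $F^*$ be the set of copies in $H$ of members of $F$. If $|F^*|\ge n^{1/2}$, consider the function counting the vertices of an edge of $\mc H$ that lie in $F^*$. Its total weight is at least $|F^*|(\Delta-\Delta^{2/3})-k\Delta^2$. Apply Theorem \ref{egj} to these functions and $g'$, with $\delta=1/2$ and degree bound $\Delta+\Delta^{2/3}$. We obtain a matching with $g'(\mc M)\le2/\Delta$ that misses at most $n^{-\Omega(1)}|F^*|\le n^{-1/b_0}|F|$ vertices of each such $F^*$. This proves the claim.

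By the minimax theorem, there is a random acceptable matching containing each edge of $\mc H$ with probability at most $2/\Delta$. Overall, each block $Q$ is used with probability at most $4w^*_Q$, and the lemma follows from \eqref{wT}.
\end{proof}

We always apply Lemma \ref{nibble} on a set $V'$ of at least $M$ vertices, to a system obtained by deleting edges from an ambient system $\nu$. We let $\mc F$ consist of the families $\{f+v:v\in V',\ \nu_\tau(v)>0\}$, for tests $\tau=(T,A)$ in $V'$ and $(r-1)$-sets $f\in A$. Each $\nu_\tau$ takes only one non-zero value. So the leave is $\gamma$-small for $(\nu,V')$, where $\gamma=\oO^{-O(1)}M^{-1/b_0}+M^{-2/5}$ is negligible.

\subsection{Cover}

Now consider a system as in Theorem \ref{tech}. The next lemma covers all edges that are not inside a smaller set $U$, while using few of the edges inside $U$.

\begin{lemma}\label{cover}
Let $U'\sub U\sub V'\sub V$, where $|U|=\lceil\eta|V'|\rceil$ and $|U'|=\lceil\eta|U|\rceil\ge M$. Suppose that $(\nu,V')$, $(\nu,U)$ and $(\nu,U')$ are $M^{-1/10}$-close on $V'$. Let $H$ be divisible, with $G[U]\sub H\sub G[V']$, and suppose that $G[V']\sm H$ is $\eta^2$-small for $(\nu,V')$ on $V'$. Then $H$ has a random packing with leave $H'$ such that
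\begin{enumerate}
\item $G[U']\sub H'\sub G[U]$, and $G[U]\sm H'$ is $\eta^2$-small for $(\nu,U)$ on $U$;
\item each $T$ with $r\le|T|\le R$ lies in a block with probability at most $\eta^{-O(1)}d_r\,\nu[T]\,|V'|^{r-|T|}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All tests are in $V'$, and `close' means $\eta\oO^{-O(1)}$-close on $V'$. The \emph{type} of an edge $e$ is $|e\sm U|$. For $E\sub G[V']$, let $\nu^E$ be obtained from $\nu$ by setting it to zero on edges outside $E$. Let $\hat\nu^E$ be obtained from $\nu^E$ by multiplying by $\rho^{-i}$ on edges of type $i$.

\step{Step 1: reserving edges.} Let $H_0=H\sm G[U']$. Both $G[V']\sm H$ and $G[U']$ are $O(\eta/\oO)$-small for $(\nu,U)$ and for $(\nu,V')$. For the first family this holds as $|U|\ge\eta|V'|$, and for the second as $\E_{U'}\nu_\tau\le2/\oO$. Thus $(\nu^{H_0},U)$ and $(\nu^{H_0},V')$ are close.

Form $Z\sub H_0$ by keeping each edge of type $i$ independently with probability $\rho^i$. In particular $H_0[U]\sub Z$. By (C2) we can fix $Z$ so that $(\hat\nu^Z,U)$ and $(\hat\nu^Z,V')$ are close. We can also ensure that $Z$ is $O(\eta/\oO)$-small for $(\nu,V')$. Indeed, the vertices $v\in U$ contribute $O(\eta/\oO)$, and by Hoeffding's inequality the others contribute at most $2\rho/\oO+M^{-1/10}$. Hence $(\nu^{H_0\sm Z},V')$ is close.

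\step{Step 2: the nibble.} By Lemma \ref{close}, we can apply Lemma \ref{nibble} to the system $\nu^{H_0\sm Z}$ on $V'$. We obtain a random packing of $H_0\sm Z$ that satisfies (ii). Its leave $L$ is $\gamma$-small for $(\nu,V')$ with $\gamma$ negligible. Fix its outcome and put $\nu^*=\hat\nu^{Z\cup L}$. As $\nu^*_\tau\le\eta^{-O(1)}\nu_\tau$ and $|V'|\le|U|/\eta$, adding $L$ has a negligible effect. So $(\nu^*,U)$ and $(\nu^*,V')$ are close.

\step{Step 3: decomposing links.} We process the sets $S\sub V'\sm U$ with $1\le|S|\le r$ in order of non-increasing size. At the step for $S$ we cover all remaining edges through $S$, using blocks $S\cup Q'$ with $Q'\sub U$ and with all edges in $Z\cup L$. Those edges of these blocks that do not contain $S$ are added to a family $F$, which is initially empty. We stop if $F$ ceases to be $\eta^2$-small for $(\nu^*,U)$ or for $(\nu,U)$.

Consider the step for $S$, where $|S|=i$. Let $\nu^\circ$ be obtained from $\nu^*$ by setting it to zero on the current $F$, so that $(\nu^\circ,U)$ is close. Define a system of order $r-i$ and block size $q-i$ on $U$, by calling $T$ good if $S\cup T$ is good, and putting
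\[ \nu^S(T)=\prod_{S'\sub S}\nu^\circ(S'\cup T),\qquad u^S(Q')=u(S\cup Q'). \]
The non-zero value of $\nu^S(T)$ depends only on $|T|$, and it is $1/\rho^id_r$ when $|T|=r-i$. Also $\nu^S[T]=\nu^\circ[S\cup T]$. A test $(T,A)$ of this system gives the same function on $U$ as the test $(S\cup T,\{S'\cup f:S'\sub S,f\in A\})$ does for $\nu^\circ$. So by Lemma \ref{close} the new system satisfies (E1) with parameters $\oO/2$ and $\eta^{O(1)}\tT$, and it is $(\oO,\eta\oO^{-O(1)})$-regular. It satisfies (E2) with parameter $M^{1/10}/2$, as $(\nu,U)$ is $M^{-1/10}$-close.

All edges of type greater than $i$ have been covered. An edge of $Z\cup L$ whose part outside $U$ is contained in $S$ has been covered if and only if it is in $F$. It follows that the edge set of the new system is the link at $S$ of the uncovered part of $H$, and so is divisible. Choose a random decomposition $D_S$ of it by (IH), and use the blocks $S\cup Q'$ for $Q'\in D_S$. These contain only uncovered edges. They are edge-disjoint, since each of their edges has at least $r-i$ vertices in $U$.

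\step{Step 4: analysis.} Let $T\sub V'$ with $r\le|T|\le R$, and put $j=|T\sm U|$. A block chosen for an $i$-set $S$ can only contain $T$ if $T\sm U\sub S$ and $|S\cup T|\le q$. In this case, by (IH), it does so with conditional probability at most
\[ \oO^{-O(1)}\rho^id_r\,\nu^*[S\cup T]\,|U|^{(r-i)-(|T|-j)}, \]
whatever the history. As $(\nu^*,V')$ is close, the sum of $\nu^*[S\cup T]$ over these $S$ is at most $\nu^*[T](2|V'|/\oO)^{i-j}$. So the conditional probabilities for all $i$-sets $S$ sum to at most
\begin{equation}\label{load}
\oO^{-O(1)}\rho^i\eta^{j-i}\,d_r\,\nu^*[T]\,|U|^{r-|T|}.
\end{equation}

An edge $e$ of type $j$ has $d_r\nu^*[e]\le\rho^{-j}$, and can only join $F$ when $i>j$. By \eqref{load}, its conditional probabilities of joining $F$ sum to at most $\oO^{-O(1)}\rho/\eta=\oO^{-O(1)}\eta^3$. Next, suppose that $f+v$ with $v\in U$ joins $F$ at the step for $S$. Then $f$ does not contain $S$, so $|f\cap U|\ge r-i$, and only one block of $D_S$ contains $f\cap U$. Hence each step adds at most $q$ such sets for each $f$.

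By (C3), applied to $\nu^*$ and to $\nu$, with probability at least $1/2$ the family $F$ stays $\eta^2$-small to the end. We condition on this event. Then $H'=G[U]\sm F$, and $F\sub H_0$, so (i) holds. Finally, (ii) follows from \eqref{load}, as $\nu^*[T]\le\eta^{-O(1)}\nu[T]$.
\end{proof}

\section{Absorption}\label{sec:abs}

In this section we prove the following lemma, which does not require regularity.

\begin{lemma}\label{absorb}
Consider an $(\oO/2,\tT,M^{12R})$-extendable system of order $r$, and a set $X$ of at most $M^2$ vertices. Then there is $\GG\sub G$, with no edge inside $X$, such that $\GG\cup L$ has a decomposition for every divisible $L\sub G[X]$.
\end{lemma}

Fix such a system, on $n\ge M^{12R}$ vertices. At any stage of the construction, a vertex is \emph{new} if it is not in $X$ and has not been used before. We will use at most $M^{10R}$ vertices in total.

A set $P$ is \emph{attached} to a disjoint set $T$ if $\nu$ is positive on every subset of $T\cup P$ that meets $P$. If $T$ is good and $|T|+t\le2q$, then we can attach a $t$-set $P$ of new vertices to $T$. Moreover, given at most $M^{10R}$ good sets $B$ of size $O(1)$, we can ensure that every $B\cup P$ is good. Indeed, when we choose the vertices of $P$ one at a time, (E1) provides at least $\oO\tT n/2\ge n/M$ candidates, and by (E2) only $O(n/M^2)$ of them are excluded.

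\subsection{Moving a vertex}

A \emph{signed graph} is a vector $J=J^+-J^-$, where $J^+$ and $J^-$ are edge-disjoint hypergraphs. Suppose that $J^\pm\sub G$. We say that $\GG\sub G$ \emph{realises} $J$ if it is disjoint from $J^+\cup J^-$, and both $\GG\cup J^+$ and $\GG\cup J^-$ have decompositions.

We use the following \emph{sum rule}. Let $\GG_1,\GG_2$ realise $J_1,J_2$, and suppose that they are disjoint from each other and from the supports of both $J_1$ and $J_2$. Suppose that $J=J_1+J_2$ is a signed graph, and let $E$ be the set of edges that cancel in this sum. Then $\GG_1\cup\GG_2\cup E$ realises $J$, since $J^\pm\cup E$ is the disjoint union of $J_1^\pm$ and $J_2^\pm$.

For a vertex $x$, we write $xJ$ for the result of adding $x$ to every set in $J$.

\begin{lemma}\label{move}
Let $r\ge2$. Let $J$ be a $K^{r-1}_{q-1}$-divisible signed $(r-1)$-graph on a set $V_J$ of $O(1)$ vertices. Let $x,y$ be two further vertices such that $V_J+x+y$ is good and $xJ$, $yJ$ are supported in $G$. Then $xJ-yJ$ is realised by an $r$-graph that uses $O(M)$ new vertices and has a new vertex in every edge.
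\end{lemma}

\begin{proof}
For each $f\in J^-$ attach a $(q-r)$-set $P_f$ of new vertices to $f+x+y$. Do this so that $V_0+x+y$ is good, where $V_0=V_J\cup\bigcup_fP_f$. Let $U$ consist of $V_0$ and $M$ uniformly random vertices outside $V_0+x+y$. With probability $1-O(1/M)$ these $M$ vertices are new, and, by (E2), $f+x+y$ is good for every $(r-1)$-set $f\sub U$. By (C1) we may also assume that $(\nu,U)$ is $M^{-1/10}$-close on $U+x+y$.

Define a system of order $r-1$ and block size $q-1$ on $U$, by calling $T$ good if $T+x+y$ is good, and putting
\[ \nu'(T)=\nu(T)\,\nu(T+x)\,\nu(T+y). \]
Its test $(T,A)$ corresponds to the test $(T+x+y,\ A\cup xA\cup yA)$ for $\nu$. So it is $(\oO/4,\tT,M^{1/10}/2)$-extendable. The members of $J^\pm$ are edges of this system, and each $f\cup P_f$ is a block. For the rest of the proof, closeness refers to this system with $u=1$.

Choose $\sigma=\oO^{O(1)}$ so that $p=\sigma\LL\le1$, and form $Z_0$ by keeping each edge $f$ independently with probability $p(f)$. By (C2), we can fix $Z_0$ so that Lemma \ref{rescale} applies to the resulting system with negligible $\eps$. Lemma \ref{nibble} then gives a packing of $Z_0$ whose leave is $\gamma$-small for $(\nu',U)$ with $\gamma$ negligible. Discard the $O(1)$ blocks that contain an $(r-1)$-subset of $V_0$, and add the blocks $f\cup P_f$ for $f\in J^-$. We obtain a packing $D^-$. It decomposes $Z\cup J^-$ for some $Z$ with no edge inside $V_J$, and none of its blocks has $r$ vertices in $V_J$.

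Now form a new system from $\nu'$ by setting it to zero on
\begin{enumerate}
\item the $(r-1)$-sets outside $Z\cup J^+$, and
\item the $r$-sets that lie inside $V_J$ or inside a block of $D^-$.
\end{enumerate}
The graphs $Z\cup J^+$ and $Z_0$ differ only in the leave and $O(1)$ further edges. Each $(r-1)$-set lies in $O(1)$ of the sets in (ii). These changes have a negligible effect on closeness, so Lemma \ref{rescale} again applies with negligible $\eps$. Also $Z\cup J^+=(Z\cup J^-)+J$ is divisible. By (IH), it has a decomposition $D^+$ in the new system.

Let $\GG$ consist of $xZ$, $yZ$, and all $r$-subsets of blocks of $D^+$ and $D^-$. These $r$-subsets are distinct edges of $G$, and none lies inside $V_J$. So every edge of $\GG$ has a new vertex. The blocks $xD^+\cup yD^-$ decompose $\GG\cup xJ^+\cup yJ^-$, and the blocks $xD^-\cup yD^+$ decompose $\GG\cup xJ^-\cup yJ^+$.
\end{proof}

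By iterating, we can move several vertices.

\begin{lemma}\label{moves}
Let $J$ be a divisible signed $r$-graph on $O(1)$ vertices, including $x_1,\dots,x_t$, with no edge inside $\{x_1,\dots,x_t\}$. Let $Y=\{y_1,\dots,y_t\}$ be a set of further vertices, such that all these vertices together form a good set. Let $J_i$ be obtained from $J$ by replacing $x_j$ with $y_j$ for all $j\le i$. Suppose that $J_0,\dots,J_t$ are supported in $G$, and that $\binom Yr$ realises $J_t$. Then $J$ is realised by an $r$-graph that uses $O(M)$ new vertices, in which every edge meets $Y$ or has a new vertex.
\end{lemma}

\begin{proof}
If $r=1$ then $J=J_t$, so assume $r\ge2$. We show by downward induction that $J_i$ is realised by an $r$-graph in which every edge lies inside $Y$, or contains some $y_j$ with $j>i$, or has a new vertex. This holds for $i=t$. No such edge is in the support of $J_i$ or of $J_{i-1}$. The link $J'=J_{i-1}(x_i)$ is divisible, and $J_{i-1}=J_i+(x_iJ'-y_iJ')$. Realise $x_iJ'-y_iJ'$ by Lemma \ref{move} and apply the sum rule. The edges that cancel contain $y_i$, so the statement holds for $i-1$.
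\end{proof}

\subsection{Anticliques}

Let $e$ be an $r$-set, which need not be an edge, and let $P$ be a $(q-r)$-set attached to $e$ such that $e\cup P$ is good. We call
\[ \nabla(e,P)=\tbinom{e\cup P}r\sm\{e\}\sub G \]
an \emph{anti-edge} on $e$. If $e\in G$ then $e\cup P$ is a block. An \emph{anticlique} on a $q$-set $B$ is a union of anti-edges $\nabla(e,P_e)$, one for each $e\in\binom Br$, where the $P_e$ are disjoint from each other and from $B$, and $B\cup\bigcup_eP_e$ is good.

We would like to move $B$ onto a block. We cannot do this directly, as the link of a vertex of $B$ is too large for a single test. So we first exchange each anti-edge for one that is chosen after the block.

\begin{lemma}\label{anti}
Any anticlique is realised by an $r$-graph that uses $O(M)$ new vertices and has a new vertex in every edge.
\end{lemma}

\begin{proof}
We choose the following sets of new vertices in turn, keeping good their union with $B$ and all the $P_e$. First attach a $q$-set $B'$ to $\es$, so that $B'$ is a block. Fix a bijection from $B$ to $B'$, and let $e'$ denote the image of $e\in\binom Br$. For each $e$, attach a $(q-r)$-set $P^*_e$ to $e\cup e'$. Finally, for each $e$, attach an $r$-set $\tilde e$ to $e\cup P_e\cup P^*_e$. Each attachment involves at most $2q$ vertices. The anticlique equals $J^*+\sum_eJ^e$, where
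\[ J^*=\sum_e\nabla(e,P^*_e)=\sum_e\tbinom{e\cup P_e^*}r-\tbinom Br,\qquad J^e=\nabla(e,P_e)-\nabla(e,P^*_e)=\tbinom{e\cup P_e}r-\tbinom{e\cup P^*_e}r. \]
These expressions show that $J^*$ and all $J^e$ are divisible.

Apply Lemma \ref{moves} to $J^*$, moving $B$ to $B'$. The intermediate graphs lie in $G$ by the choice of the $P^*_e$. The final graph is realised by $\binom{B'}r$, as $B'$ and all $e'\cup P^*_e$ are blocks. Next apply Lemma \ref{moves} to each $J^e$, moving $e$ to $\tilde e$. The intermediate graphs lie in $G$ by the choice of $\tilde e$. The final graph is realised by $\{\tilde e\}$, as $\tilde e\cup P_e$ and $\tilde e\cup P^*_e$ are blocks.

Each edge of each resulting realisation has a vertex that appears in no other realisation and in no edge of $J^*$ or any $J^e$. So we can add the $J^e$ to $J^*$ one at a time by the sum rule. The edges that cancel meet some $P^*_e$, and so have a new vertex.
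\end{proof}

\subsection{The absorber}

We need a small generating set for the divisible graphs on $X$. Compare the edge-intersecting integral decompositions of Henderson and Postle \cite{HP}.

\begin{lemma}\label{int}
Let $W$ be a $(q+r)$-set disjoint from $X$, and let $\mc Q$ be the family of $q$-subsets of $X\cup W$ with at most $r$ vertices in $X$. Then any divisible $L\sub\binom Xr$ can be written as $\sum_{B\in\mc Q}\Phi_B\binom Br$ with integers $\Phi_B=O(|L|)$.
\end{lemma}

\begin{proof}
Suppose that $J$ is divisible and supported on $r$-subsets of $X\cup W$ with at most $j$ vertices in $X$. For each $S\in\binom Xj$, the link $J(S)$ is divisible and supported in $W$. By Theorem \ref{gjw} it is an integer combination of copies of $K^{r-j}_{q-j}$ in $W$. By choosing such combinations for a basis of the lattice of divisible vectors on $W$, we can make the coefficients linear in $J(S)$, and so of $\ell_1$-norm $O(\|J(S)\|_1)$. Add $S$ to each of these cliques, and subtract all the resulting combinations from $J$. The new vector is divisible, has norm $O(\|J\|_1)$, and is supported on sets with fewer than $j$ vertices in $X$. Starting with $J=L$, do this for $j=r,\dots,0$.
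\end{proof}

\begin{proof}[Proof of Lemma \ref{absorb}]
Choose a set $W$ of $q+r$ new vertices such that $S\cup W$ is good for all $S\sub X$ with $|S|\le r$. Then the $O(M^{2r})$ members of $\mc Q$ are good. Let $N=O(M^{2r})$ be a positive integer bounding all coefficients in Lemma \ref{int}. For an $r$-set $e\sub X\cup W$, let $t_e$ be the number of members of $\mc Q$ that contain $e$. We build $\GG$ from three kinds of pieces, always using new vertices.

\begin{enumerate}
\item On each $B\in\mc Q$, build $2N$ anticliques. We call their anti-edges \emph{ports}. There are $2Nt_e$ ports on $e$.
\item On each $r$-set $e\sub X\cup W$, build $Nt_e$ \emph{fake edges}. A fake edge is obtained by choosing a $(q-r)$-set $P$ and taking an anti-edge on each $r$-subset of $e\cup P$ other than $e$. We choose its vertices so that together with those of any one port on $e$ they form a good set. Thus the union of a port and a fake edge on the same $e$ is an anticlique.
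\item For each anticlique in (i), and each anticlique formed by a port and a fake edge in (ii), add a realisation given by Lemma \ref{anti}.
\end{enumerate}
These pieces are edge-disjoint and have no edge inside $X$. There are $O(M^{8r})$ realisations, so we use $O(M^{8r+1})\le M^{10R}$ vertices, as promised. Each realisation has a decomposition by itself, and also together with its anticlique.

Let $L\sub G[X]$ be divisible, and take $\Phi$ from Lemma \ref{int}. For each $B\in\mc Q$, decompose $N-\Phi_B$ of the anticliques on $B$ together with their realisations. The number of ports that remain on $e$ is
\[ 2Nt_e-\sum_{B\supseteq e}(N-\Phi_B)=Nt_e+L_e. \]
If $e\in L$, combine $e$ with one of these ports to form a block. Pair the other $Nt_e$ ports with the fake edges on $e$, and decompose each pair together with its realisation. Decompose every unused realisation by itself. This decomposes $\GG\cup L$.
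\end{proof}

\section{The decomposition theorems}\label{sec:proofs}

\subsection{Completing the induction}

\begin{proof}[Proof of Theorem \ref{tech}]
We continue with the notation of Subsection \ref{sub:par}. Put $n_0=n$ and $n_{t+1}=\lceil\eta n_t\rceil$, and let $\ell$ be least with $n_\ell\le M^2$. Then $\ell\ge1$ and $n_{\ell+1}\ge M$. Order $V$ uniformly at random. Let $U_t$ consist of the first $n_t$ vertices, let $X=U_\ell$, and let $Y$ consist of the last $M^{130R}$ vertices. Note that $Y$ is disjoint from $U_1$.

By (C1), with probability at least $1/2$ the following both hold. Each $(\nu,U_t)$ with $t\le\ell+1$ is $M^{-1/10}$-close on $U_{\max(t-2,0)}$, and $(\nu,X\cup Y)$ is $M^{-13R}$-close on $X\cup Y$. We condition on this event.

The system induced on $X\cup Y$ is $(\oO/2,\tT,M^{12R})$-extendable. Let $\GG$ be the absorber for $X$ that Lemma \ref{absorb} gives in this system. Taking $L=\es$ shows that $\GG$ is divisible. Every edge of $\GG$ meets $Y$, so $H^0=G\sm\GG$ contains $G[U_1]$. Also $\GG$ is $\eta^2$-small for $(\nu,V)$, since $|X\cup Y|/\tT n\le\eta^2$.

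For $t=0,\dots,\ell-1$, apply Lemma \ref{cover} to $H^t$ with $(V',U,U')=(U_t,U_{t+1},U_{t+2})$, and let $H^{t+1}$ be the leave. Conclusion (i) of that lemma supplies the hypothesis for the next application. The last leave $H^\ell\sub G[X]$ is divisible, so $\GG\cup H^\ell$ has a decomposition. This completes a decomposition of $G$.

It remains to check that it is diffuse. Let $T$ be a clique with $r\le|T|\le R$. We have $\mb P(T\sub U_t)\le2(n_t/n)^{|T|}$. So $T$ lies in a block from Lemma \ref{cover} with probability at most
\[ \sum_t2(n_t/n)^{|T|}\,\eta^{-O(1)}d_r\,\nu[T]\,n_t^{r-|T|}=\eta^{-O(1)}d_r\,\nu[T]\,n^{r-|T|}\sum_t(n_t/n)^r, \]
and the last sum is at most $2$. Any other block lies in $X\cup Y$, and $\mb P(T\sub X\cup Y)\le2|X\cup Y|^Rn^{-|T|}\le n^{r-|T|}$. As $d_r\nu[T]\ge1$, the decomposition is $\eta^{-O(1)}$-diffuse, and so $\oO^{-b}$-diffuse.
\end{proof}

For the rest of this section we take $R=r$. Given an $r$-multigraph $G$ and a number $d$, we put $\nu(e)=1/d$ for each edge $e$ of $G$, and $\nu(e)=0$ for other $r$-sets. Then every test satisfies $\nu_\tau\le\tT^{-1}$, where
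\[ \tT=d^s,\qquad s=\tbinom{2q-1}{r-1}\le(2q)^{r-1}. \]

\subsection{Typical hypergraphs}

\begin{proof}[Proof of Theorem \ref{main}]
We may assume $d>0$. Let $\kappa,b$ be as in Theorem \ref{tech}, and let $\eps>0$ be a small constant depending on $q$. It suffices to choose the good sets so that (E2) holds with $m=2^b\tT^{-\kappa}$, and $\E_V\nu_\tau=1\pm\eps$ for every test. Indeed, $u=1$ then gives $\LL=1\pm O(\eps)$, so Theorem \ref{tech} applies with $\oO=1/2$.

\step{Case (i).} We may assume $h\ge2\kappa s$. For small $c_0$, typicality shows that any $A$ of size $2\kappa s$ has $1\le|N_G(A)|\le2d^{2\kappa s}n$. Hence $\tT^{-\kappa}\le\sqrt{2n}$. Let every set be good. Then (E2) holds with $m=n/2q$, and $\E_V\nu_\tau=1\pm O(c+1/\tT n)$, as required.

\step{Case (ii).} We may assume $c\le c_0\tT^{\kappa r2^r}$. The average degree of an $(r-1)$-set is $d(n-r+1)$, so $c\ge1/n$. Let $\xi=\xi_0\tT^\kappa$, where $\xi_0$ is a small constant, and take $c_0$ small in terms of $\xi_0$.

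For $F:V^j\to\mb R$, define the cut norm
\[ \|F\|=\max\Big|\E_{x\in V^j}F(x)\prod_{i=1}^jg_i(x)\Big|, \]
where the maximum is over functions $g_i:V^j\to[-1,1]$ such that $g_i$ does not depend on $x_i$. For $1\le j\le r$ and a family $\mc I$ of $(r-j)$-sets, let $F_{\mc I}(x_1,\dots,x_j)$ be the indicator that $I\cup\{x_1,\dots,x_j\}$ is an edge for all $I\in\mc I$. Call a set $T$ of size at most $2q$ good if
\begin{equation}\label{good}
\|F_{\mc I}-d^{|\mc I|}\|\le(|T'|+1)\,\xi^j\qquad\text{for all }T'\sub T,\quad1\le j\le r,\quad\mc I\sub\tbinom{T'}{r-j}.
\end{equation}

First we check that every $T$ with $|T|\le r$ is good. We use the usual octahedron bound (see \cite{CG}), which follows from $j$ applications of the Cauchy--Schwarz inequality:
\[ \|F\|^{2^j}\le\E_{x^0,x^1\in V^{j-1}}\Big(\E_{v\in V}\prod_{z\in\{0,1\}^{j-1}}F(x_1^{z_1},\dots,x_{j-1}^{z_{j-1}},v)\Big)^2. \]
Take $F=F_{\mc I}-d^{|\mc I|}$, and suppose that the coordinates of $x^0,x^1$ are distinct and outside $T$. When we expand the inner product, each term involves the common neighbourhood of at most $2^{j-1}|\mc I|\le2^{j-1}\binom rj\le h_r$ distinct $(r-1)$-sets. By typicality the main terms cancel, and the inner average is $O(c)$. The other choices of $x^0,x^1$ contribute $O(1/n)$. So $\|F\|=O(c^{1/2^r})\le\xi^r$, which gives \eqref{good}.

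Next let $T$ be good, with $|T|<2q$. We show that $T+v$ is good for all but $O(\xi n)$ vertices $v$. For $T'\sub T$, any $\mc I\sub\binom{T'+v}{r-j}$ has the form $\mc I_0\cup v\mc I_1$, where $\mc I_0\sub\binom{T'}{r-j}$ and $\mc I_1\sub\binom{T'}{r-j-1}$. If $\mc I_1$ is empty there is nothing to check. Otherwise $j<r$, and
\[ F_{\mc I}-d^{|\mc I|}=F_{\mc I_0}\big(F_{\mc I_1}(\cdot,v)-d^{|\mc I_1|}\big)+d^{|\mc I_1|}\big(F_{\mc I_0}-d^{|\mc I_0|}\big). \]
The second term has norm at most $(|T'|+1)\xi^j$. For each $v$, choose functions $g_1,\dots,g_j$ that attain the norm of the first term with positive sign. Regarded as functions of $(x,v)$, and together with $g_{j+1}=F_{\mc I_0}$, they are admissible for the cut norm on $V^{j+1}$. So the average over $v$ of the norm of the first term is at most $\|F_{\mc I_1}-d^{|\mc I_1|}\|\le2q\xi^{j+1}$. This norm therefore exceeds $\xi^j$ for at most $2q\xi n$ vertices $v$. There are $O(1)$ choices of $T',j,\mc I_0,\mc I_1$, so the assertion follows.

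As $1/n\le\xi$, we obtain (E2) with $m=\Omega(1/\xi)\ge2^b\tT^{-\kappa}$. Finally, \eqref{good} with $j=1$ gives $\E_V\nu_\tau=1\pm O(\xi/\tT)=1\pm\eps$ for every test.
\end{proof}

\subsection{Multigraphs}

\begin{proof}[Proof of Theorem \ref{main+}]
We remove cliques from $G$ until we reach a simple $r$-graph to which Theorem \ref{tech} applies. Let every set be good. Define $u$ on blocks by \eqref{weights}, and put $u=1$ elsewhere. After replacing $\oO$ by a fixed power of itself, the system is $(\oO,\tT,n/2q)$-extendable and $u$ takes values in $[\oO,\oO^{-1}]$. Define $\eta$ and $M$ as in Subsection \ref{sub:par}, where now $\kappa',b'$ are the constants of Theorem \ref{tech} for order $r$. By taking $C$ large in terms of $r$, and $b$ large, we ensure that $n/2q\ge M$ and that $\LL(e)=(1\pm\eta)G_e$ for every edge $e$. In particular $G_e\le\oO^{-O(1)}$.

Form a simple $r$-graph $Z$ by including each distinct edge $e$ independently with probability $p(e)=\eta\LL(e)$. By (C2) and Hoeffding's inequality, we can fix $Z$ so that Lemma \ref{rescale} applies to it with $\sigma=\eta$ and negligible $\eps$, and so that $Z$ is $\eta\oO^{-O(1)}$-small for $(\nu,V)$.

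Let $H=G-Z$, and let $\nu'$ be obtained from $\nu$ by multiplying by $H_e/G_e$ at each edge $e$. Then $(\nu',V)$ is $\eta\oO^{-O(1)}$-close, so the function $\LL'$ of Lemma \ref{close} satisfies $\LL'(e)=(1\pm\eta\oO^{-O(1)})G_e$. Now consider the system on the support of $H$, and give each of its blocks $Q$ the value $u(Q)\prod_{e\in\binom Qr}H_e/G_e$, which is at least $2^{-k}\oO$. At an edge $e$, the function \eqref{rec} for this system equals $\LL'(e)H_e/G_e=(1\pm\eta\oO^{-O(1)})H_e$. So Lemma \ref{nibble} gives a packing of $H$ with leave $L$, where the support of $L$ is $\gamma$-small for $(\nu,V)$ with $\gamma$ negligible.

We cover the edges of $L$ in turn, with multiplicity. For $e\in L$, choose uniformly at random a block containing $e$ whose other edges lie in $Z\sm F$, and add those other edges to $F$. Here $F$ is initially empty, and we stop if it ceases to be $\eta^{\sqrt a}$-small for $(\nu,V)$. Until then, Lemma \ref{rescale} shows that the system on $Z\sm F$ is
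\begin{equation}\label{last}
(\eta^{O(1)},\tT,M)\text{-extendable and }(\eta^{O(1)},\eta^{\sqrt a-O(1)})\text{-regular}.
\end{equation}
In particular, there are at least $\eta^{O(1)}d^{k-1}n^{q-r}$ choices at each step.

Fix $e'\in Z$. If $|e\sm e'|=j\ge1$, then by \eqref{count} the block for $e$ contains $e'$ with conditional probability at most $\eta^{-O(1)}d\,\nu[e\cup e']\,n^{-j}$. To sum over $e\in L$, choose the vertices of $e\sm e'$ one at a time, using the smallness of $L$ for the last vertex and (E1) for the others. This gives $\sum_e\nu[e\cup e']\le\oO^{-O(1)}\gamma n^j/d$. So the conditional probabilities of adding $e'$ to $F$ have negligible sum. By (C3), with positive probability the process never stops.

The uncovered edges now form the simple divisible $r$-graph $Z\sm F$. By \eqref{last} and Theorem \ref{tech}, it has a decomposition.
\end{proof}

\section{Constructions}\label{sec:sharp}

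Here we prove Theorem \ref{sharp}. All parameters other than $n$ are fixed. We write $K^r_r(N)$ for the complete $r$-partite $r$-graph with parts of size $N$.

\subsection{Sparse examples}

We take a random $r$-graph with no cliques and correct its divisibility. We use \cite[Lemma 5.10]{K}, with $(r,r-1)$ in place of $(q,r)$. For large $n$, it gives an $r$-graph $\mc S$ on $n$ vertices with all $(r-1)$-degrees less than $n^{0.01}$, such that any $r$-graph on these vertices has the same $(r-1)$-degrees as some integer vector supported on $\mc S$.

\begin{proof}[Proof of Theorem \ref{sharp}(i)]
Let $G_0$ be the binomial random $r$-graph with edge probability $p=n^{-1/3(h+\beta)}$. As $n^qp^k\to0$, w.h.p.\ $G_0$ contains no $K^r_q$. Also w.h.p.\ $|N_{G_0}(A)|=p^{|A|}n\pm n^{3/5}$ whenever $|A|\le h$. Fix such a $G_0$, and let $N=r!\,q!$. There is a multigraph $J$ supported on $\mc S$, with multiplicities less than $N$, whose $(r-1)$-degrees are congruent to those of $G_0$ modulo $N$.

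For each edge $e$ of $J$ in turn, with multiplicity, choose uniformly at random a copy of $K^r_r(N)$ containing $e$ whose other edges avoid $G_0\cup F$, and add those other edges to $F$. Here $F$ is initially empty. While all $(r-1)$-degrees of $F$ are at most $n^{1/2}$, a proportion $1-o(1)$ of the copies is available. So a given $(r-1)$-set $f$ lies in the chosen copy with conditional probability $O(n^{-|f\sm e|})$. There are $O(n^{i+0.01})$ edges $e$ of $J$ with $|f\sm e|=i$, so these probabilities sum to $O(n^{0.01})$. By Lemma \ref{dom}, w.h.p.\ the degrees of $F$ stay below $n^{1/2}$ throughout.

Let $G=G_0\cup F$. The $(r-1)$-degrees of $K^r_r(N)$ are $0$ or $N$, so all $(r-1)$-degrees of $G$ are multiples of $N$. For $i<r$, summing over the $(r-1)$-sets that contain a given $i$-set shows that its degree is a multiple of $N/(r-i)$, and so of $q!$. Thus $G$ is divisible.

The density of $G$ is $d=p\pm O(n^{-2/5})$, and $|N_G(A)|=d^{|A|}n\pm O(n^{3/5})$ for $|A|\le h$. As $d^{h+\beta}n\sim n^{2/3}$, it follows that $G$ is $(c_0d^\beta,h)$-typical. Every $K^r_q$ in $G$ uses an edge of $F$, and $|F|=o(|G|)$. So $G$ has no decomposition.
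\end{proof}

\subsection{Dense examples}

Choose $j<r$ with $2^{j-1}\binom rj=h_r$. This is possible, as the value for $j=r-1$ is at least the value for $j=r$. We will make the $j$-uniform links of the $(r-j)$-subsets of one edge intersect in a $j$-graph with no large clique, in a way that fewer than $h_r$ neighbourhoods cannot detect.

Order the vertices. For each $(j-1)$-set $S$ independently, choose signs $g_1(S),\dots,g_j(S)\in\{\pm1\}$ uniformly at random subject to their product being $1$. For $B=\{x_1<\dots<x_j\}$, put
\[ \psi(B)=-\prod_{i=1}^jg_i(B\sm\{x_i\}). \]
By Ramsey's theorem there is $t=t(j)$ such that any $t$ vertices contain a $j$-set $B$ whose $(j-1)$-subsets all have the same vector of signs. For this set $\psi(B)=-1$. We take $q_0(r)=r+t$. Since $t(1)=1$ and $t(2)=3$, this gives $q_0(2)=3$ and $q_0(3)=6$.

\begin{lemma}\label{parity}
Let $\mc B$ be a non-empty family of fewer than $2^{j-1}$ sets of size $j$, all containing a vertex $v$. Then $\prod_{B\in\mc B}\psi(B)$ is a uniformly random sign, even given the signs of all sets $S$ that do not contain $v$.
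\end{lemma}

\begin{proof}
For a $(j-1)$-set $S$ containing $v$, let $N_i(S)$ be the number of $B\in\mc B$ from which $S$ is obtained by deleting the $i$th element. It suffices to find an $S$ for which the $N_i(S)$ do not all have the same parity. Suppose that there is none. Then we have the following replacement property. If $B\in\mc B$, $x\in B\sm\{v\}$ and some $N_i(B\sm\{x\})$ is zero, then all of these numbers are even, so another member of $\mc B$ is obtained by replacing $x$ with a vertex in the same position.

We also use a simple fact, proved by induction on $l$. If a non-empty set of $l$-tuples is such that each member can be changed in any one coordinate to give another member, then it has at least $2^l$ members.

Suppose first that $v$ has the same position in all members of $\mc B$. If $x<v$ then $N_j(B\sm\{x\})=0$, and if $x>v$ then $N_1(B\sm\{x\})=0$. So all $j-1$ positions other than that of $v$ allow replacement. This gives $|\mc B|\ge2^{j-1}$, a contradiction.

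Otherwise, consider the members in which $v$ has the latest position that occurs. Among these, let $\mc B^+$ consist of those whose first element $x_0$ is as small as possible. Note that $x_0<v$. Let $B\in\mc B^+$ and $x\in B\sm\{v,x_0\}$. Adding a vertex before $x_0$ to $B\sm\{x\}$ gives a set with a smaller first element, in which the position of $v$ is at least as late. So $N_1(B\sm\{x\})=0$. Hence $x$ can be replaced, and the result is again in $\mc B^+$. Thus $|\mc B^+|\ge2^{j-2}$. By symmetry, there are at least $2^{j-2}$ further members in which $v$ has the earliest position that occurs. Again $|\mc B|\ge2^{j-1}$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(ii)]
Fix an $r$-set $e$. For each $j$-set $B$ disjoint from $e$, its \emph{class} consists of the $\binom rj\ge2$ sets $I\cup B$ with $I\in\binom e{r-j}$. Given $\psi$, choose signs $\chi$ on each class independently, uniformly at random subject to their product being $\psi(B)$. Put $\chi(e)=1$, and give every other $r$-set an independent uniform sign. Let $G_0$ consist of the $r$-sets with sign $1$. Any $q$-set containing $e$ contains a class with product $-1$, so $e$ lies in no $K^r_q$ of $G_0$. We establish three properties that hold w.h.p.

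First, let $A$ be a non-empty family of fewer than $h_r$ sets of size $r-1$, and let $V_A=e\cup\bigcup A$. Condition on all $g_i(S)$ with $S\sub V_A$. Then the products $\prod_{f\in A}\chi(f+v)$ for $v\notin V_A$ are independent. Each is clearly uniform unless the sets $f+v$ form a union of classes. In that case there are fewer than $2^{j-1}$ classes, so it is uniform by Lemma \ref{parity}. By Hoeffding's inequality, w.h.p.\ the sum of these products over $v$ is $O(n^{2/3})$ for every such $A$. Expanding $\prod_{f\in A}(1+\chi(f+v))/2$, we deduce that
\begin{equation}\label{half}
|N_{G_0}(A)|=2^{-|A|}n\pm O(n^{2/3})\qquad\text{whenever }|A|<h_r.
\end{equation}

Second, for each $x\in e$, every class has a member containing $x$, as $j<r$. So $G_0-x$ is a uniformly random $r$-graph. Every edge other than $e$ avoids some $x\in e$. Hence w.h.p.\ every such edge lies in $(1\pm O(n^{-1/3}))2^{1-k}n^{q-r}/(q-r)!$ copies of $K^r_q$.

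Third, a copy of $K^r_r(q!)$ containing $e$ has at most one edge in each class, so it lies in $G_0$ with constant probability. Given $\psi$, copies that meet only in $e$ do so independently. Hence w.h.p.\ $G_0$ contains such a copy $\Sigma$. Note that $\Sigma$ is divisible.

Fix $G_0$ with these three properties. Apply Theorem \ref{egj}, with $\delta=1/2q$, to the $k$-graph of copies of $K^r_q$ in $G_0$. For each $(r-1)$-set $f$, use the weight function that counts the edges of a copy that contain $f$. We obtain a packing whose leave has all $(r-1)$-degrees $o(n)$. Discard the $O(1)$ cliques that share an edge with $\Sigma$, and let $G$ be the union of $\Sigma$ and the remaining cliques. Then $G$ is divisible. By \eqref{half}, it is $(o(1),h_r-1)$-typical with density $1/2+o(1)$. Its edge $e$ lies in no $K^r_q$, so it has no decomposition.
\end{proof}

\section{Conclusion}\label{sec:end}

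Three questions remain open. First, we have made no attempt to optimise $C(r)$, and the least $h$ for which a constant error suffices is determined only up to this factor, even for graphs. Second, for $r\ge3$ we have shown that $h_r$ is necessary only when $q\ge q_0(r)$, and smaller cliques may need less. Third, the examples for Theorem \ref{sharp}(i) are sparse. If one reinstates a hypothesis $d>n^{-\alpha}$, with $\alpha$ small in terms of $q$, then we do not know whether $h$ can be independent of $q$ while $c$ is at the same time independent of $d$.

\end{document}
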